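# The linearized quantum Boltzmann equation for weakly interacting lattice fermions at all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice fermions in thermal equilibrium with a pair interaction of strength $\lambda\to0$. The Hubbard model in dimension $d\ge3$, at any positive temperature, is included. We prove that on the space-time scale $\lambda^{-2}$ the covariance of the phase-space density follows the linearized Boltzmann–Nordheim equation, for all kinetic times. We also prove the predicted damping of the two-point function for all kinetic times. The proof adapts the duality and pruning method that Bodineau, Gallagher, Saint-Raymond and Simonella introduced for hard spheres.

## 1. Results

### 1.1 The model

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with dual lattice $\Lambda^*\subset\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. The measure $dk$ on $\mathbb T^d$ has mass one. Let $a_{x\sigma}$, for $x\in\Lambda$ and $\sigma\in\{1,\dots,m\}$, be fermionic annihilation operators, and put $a_{k\sigma}=|\Lambda|^{-1/2}\sum_xe^{-ikx}a_{x\sigma}$.

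Fix real, even, smooth functions $\omega,\hat V$ on $\mathbb T^d$. Put $V(x)=|\Lambda|^{-1}\sum_k\hat V(k)e^{ikx}$ and
$$H=\sum_{k,\sigma}\omega(k)a^*_{k\sigma}a_{k\sigma}+\lambda H_1,\qquad H_1=\frac12\sum_{x,y,\sigma,\sigma'}V(x-y)\,a^*_{x\sigma}a^*_{y\sigma'}a_{y\sigma'}a_{x\sigma}.$$
Write $\alpha_t(A)=e^{itH}Ae^{-itH}$. Let $\langle\cdot\rangle$ be the Gibbs state of $H$ at fixed inverse temperature $\beta\in(0,\infty)$ and chemical potential $\mu\in\mathbb R$. Define
$$f=\frac1{1+e^{\beta(\omega-\mu)}},\qquad f_\lambda(k)=\langle a^*_{k\sigma}a_{k\sigma}\rangle,$$
$$\omega_\lambda(k)=\omega(k)+\frac\lambda{|\Lambda|}\sum_{k'}\big(m\hat V(0)-\hat V(k-k')\big)f_\lambda(k').$$

We make one further assumption: there are $C,\eta>0$ such that for all $\epsilon>0$,
$$\big|\{(k_1,k_2,k_3):\ |\nabla\omega(k_i)-\nabla\omega(k_3)|\le\epsilon\text{ for }i=1,2\}\big|\le C\epsilon^{4+\eta}.\tag{D}$$

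Nearest-neighbour hopping, $\omega(k)=-2\sum_i\cos k^i$, satisfies (D) for every $d\ge3$. Indeed, in one variable the set $\{k':|\sin k'-\sin k|\le\epsilon\}$ has measure at most $C\epsilon(\epsilon+\cos^2k)^{-1/2}$. The square of this bound has integral at most $C\epsilon^{3/2}$. So the set in (D) has measure $O(\epsilon^{3d/2})$. The Hubbard model is the case $m=2$, $\hat V=\pm1$.

### 1.2 The kinetic equation

Put $k_4=k_1+k_2-k_3$. For a function $g$ write $g_i=g(k_i)$, $\tilde g=1-g$ and $\Delta g=g_1+g_2-g_3-g_4$. Let $\Omega=\Delta\omega$ and
$$\mathcal M=\tfrac m2\big(\hat V(k_1-k_3)^2+\hat V(k_1-k_4)^2\big)-\hat V(k_1-k_3)\hat V(k_1-k_4)\ge0 .$$
The Boltzmann–Nordheim, or Uehling–Uhlenbeck, equation is
$$\partial_\tau\varrho_1+\nabla\omega(k_1)\cdot\nabla_x\varrho_1=2\pi\int\delta(\Omega)\,\mathcal M\,(\tilde\varrho_1\tilde\varrho_2\varrho_3\varrho_4-\varrho_1\varrho_2\tilde\varrho_3\tilde\varrho_4)\,dk_2dk_3 .$$
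With $\mathcal K=\mathcal M(f_2\tilde f_3\tilde f_4+\tilde f_2f_3f_4)$, define
$$\nu(k_1)=\int_0^\infty\!dr\!\int e^{ir\Omega}\mathcal K\,dk_2dk_3,\qquad \mathcal Lg(k_1)=\int_{\mathbb R}\!dr\!\int e^{ir\Omega}\mathcal K\,\Delta g\,dk_2dk_3.\tag{1}$$
The $r$-integrals converge absolutely (Section 2). Setting $\varrho=f+f\tilde fg$ and linearizing gives $\partial_\tau g+\nabla\omega\cdot\nabla_xg=-\mathcal Lg$. We use the inner product $(h,g)_f=m\int f\tilde f\,\bar hg\,dk$.

### 1.3 The theorem

For $p\in\Lambda^*$ define the fluctuation field
$$\zeta_p(g)=|\Lambda|^{-1/2}\sum_{k,\sigma}g(k)\big(a^*_{k+p,\sigma}a_{k\sigma}-\langle a^*_{k+p,\sigma}a_{k\sigma}\rangle\big).$$

**Theorem.** Assume (D) and put $\ell=\log(1/\lambda)$. There is $c>0$, depending only on $\omega,\hat V,m,\beta,\mu$, such that the following hold with $\tau_*=c\log\ell$.

**(a)** For all small $\lambda>0$,
$$\limsup_{L\to\infty}\ \sup_{0\le\tau\le\tau_*}\ \max_{k\in\Lambda^*}\Big|\langle a^*_{k\sigma}\,\alpha_{\tau/\lambda^2}(a_{k\sigma})\rangle-f(k)e^{-i\tau\omega_\lambda(k)/\lambda^2-\tau\nu(k)}\Big|\le e^{-\ell^{1/3}}.$$

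**(b)** Fix $g,h\in C^\infty(\mathbb T^d)$ and $q\in\mathbb R^d$. For all small $\lambda>0$, and any $p=p_L\in\Lambda^*$ with $p_L\to\lambda^2q$,
$$\limsup_{L\to\infty}\ \sup_{0\le\tau\le\tau_*}\Big|\langle\zeta_p(h)^*\,\alpha_{\tau/\lambda^2}(\zeta_p(g))\rangle-\big(h,e^{\tau(iq\cdot\nabla\omega-\mathcal L)}g\big)_f\Big|\le e^{-\ell^{1/3}}.$$

Since $\tau_*\to\infty$, every fixed kinetic time is covered. This determines the Green–Kubo integral at frequencies of order $\lambda^2$.

**Corollary.** Let $\mathcal J=\zeta_0(\partial_1\omega)$ be the normalized particle current. For every $z$ with $\operatorname{Re}z>0$,
$$\lim_{\lambda\to0}\limsup_{L\to\infty}\Big|\lambda^2\int_0^\infty e^{-z\lambda^2t}\langle\mathcal J\alpha_t(\mathcal J)\rangle\,dt-\big(\partial_1\omega,(z+\mathcal L)^{-1}\partial_1\omega\big)_f\Big|=0 .$$

### 1.4 Previous results and what is new

Deriving the quantum Boltzmann equation from many-body dynamics is a long-standing problem. There are conditional derivations [4] and term-by-term results [1]. For classical waves, Lukkarinen and Spohn [11] proved the analogue of (a) for small $\tau$ and $d\ge4$, and Deng and Hani [3] derived the wave kinetic equation for long times.

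Lukkarinen and Spohn [10] proposed the two quantum equilibrium correlations studied here. They called the density correlation in (b) "considerably more difficult to handle".

The best previous quantum result is due to Madsen, Nam, Spohn and Tran [12]. They prove the limit in (a) for spinless fermions, **$d\ge4$ and sufficiently small $\tau$**. They assume dispersive, interference and crossing bounds for $\omega_\lambda$, which we replace by the different hypothesis (D). They note that long kinetic times require new ingredients.

Part (a) removes the short-time restriction and reaches $d=3$. It involves only the collision frequency $\nu$. Part (b) derives the whole linearized equation, with its gain and transport terms. To my knowledge (b) was not known on any interval of kinetic time. The nonlinear equation is not treated here.

### 1.5 Method

Following [2], we evolve the observable along collision trees, discard trees that grow too fast, and stop at the first recollision. Discarded terms are bounded in $L^2$ of the invariant state by a quasi-orthogonality estimate. Stationarity also controls the remainder in [11, 12].

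The quantum setting requires three changes.

- Observables are expanded in Wick polynomials of the *interacting* state, in the sense of [8, 9].
- Tree edges carry the self-energy, as in [5]. All recollisions then follow from one estimate on the probability that two leaves meet.
- Pruning is done by an artificial damping beyond a moving threshold. This is related to the partial time integration of [6, 11].

We use two external results: Salmhofer's clustering theorem and Bogoliubov's inequality. Both are stated where they are needed.

## 2. Parameters and dispersion

All statements are for $\lambda$ small and then $L\ge L_0(\lambda)$. Constants $C$ do not depend on $\lambda$ or $L$. Set
$$J=\lceil\ell^{0.55}\rceil,\qquad N=2J,\qquad R=e^{\ell^{0.4}},\qquad M(\tau)=\ell^{0.35}e^{2C_1\tau},\qquad T=\tau_*/\lambda^2 .$$
The constant $C_1$ is fixed in Lemma 7 and depends only on the model. We take $c=0.01/C_1$, so that $M(\tau_*)=\ell^{0.37}<J$.

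We write **$X\lessapprox Y$ if $X\le R^{CN}Y$**. The factor $R^{CN}=e^{O(\ell^{0.95})}$ is $\lambda^{-o(1)}$. It absorbs $(CN)^{CN}$ and $e^{CN\tau_*}$.

Let $P_t$ be the convolution kernel on $\Lambda$ of the Fourier multiplier $e^{it\omega_\lambda}$. Then $\|P_t\|_2=1$. By reflection symmetry $\omega_\lambda$ is even, so $\bar P_t=P_{-t}$.

**Lemma 1.** There is $\gamma\in(0,\frac14]$ such that, with $b(t)=(1+|t|)^{-1/2-\gamma}$,
$$\|P_t\|_4\le Cb(t)\qquad\text{for }|t|\le\ell\lambda^{-2}.$$
The kernel of $e^{it\omega}$ on $\mathbb Z^d$ satisfies the same bound for all $t$.

*Proof.* The quantity $\|P_t\|_4^4$ is a Riemann sum for $\int e^{it\Omega_\lambda}dk_1dk_2dk_3$, where $\Omega_\lambda=\Delta\omega_\lambda$. In every $C^r$ norm, $\omega_\lambda-\omega=O(\lambda)$ uniformly in $L$. So it suffices to bound the integral for $|t|\ge1$.

Choose $\delta>0$ with $(\frac12-\delta)(4+\eta)>2$, and put $\epsilon=|t|^{-1/2+\delta}$. Then $\epsilon\ge\lambda$. Insert a smooth cutoff $\chi(\nabla\Omega_\lambda/\epsilon)$, with $\chi=1$ near $0$.

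On the support of the cutoff, $|\nabla\Omega|\le C\epsilon$. The four velocities $\nabla\omega(k_i)$ then agree up to $C\epsilon$, so this part is at most $C\epsilon^{4+\eta}$ by (D). In the remaining part, each integration by parts along $\nabla\Omega_\lambda$ gains a factor $O((|t|\epsilon^2)^{-1})=O(|t|^{-2\delta})$. That part decays faster than any power of $t$. The same proof applies with $\lambda=0$. ∎

We will use
$$\int_a^\infty b^2\le C(1+a)^{-2\gamma},\qquad b^2*b\le Cb.\tag{2}$$
For the second bound, split $\int b(r)^2b(t-r)dr$ at $|r|=|t|/2$ and use $b\in L^2$.

**The collision operator.** Expand $\mathcal K$ in its absolutely convergent Fourier series. Up to a phase, each inner integral in (1) becomes the Fourier transform of a pointwise product of three shifted free kernels. In the terms with $g_2$, $g_3$ or $g_4$, one of the three is convolved with the kernel of $g$.

Hölder's inequality with exponents $4,4,2$ bounds these integrals by $Cb(r)^2$, respectively $Cb(r)^2\|g\|_{L^2}$, uniformly in $k_1$. Hence $\nu$ is continuous, and $\mathcal L=2\operatorname{Re}\nu+\mathcal L'$ with $\mathcal L':L^2\to C(\mathbb T^d)$ bounded.

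The same bound shows that the measures integrated below have continuous densities when pushed forward by $\Omega$. This gives $\delta(\Omega)$ its meaning. The identity
$$f_1\tilde f_1\mathcal K=\mathcal Mf_1f_2\tilde f_3\tilde f_4\,(\tilde f_1+f_1e^{\beta\Omega})$$
and symmetrization give
$$(h,\mathcal Lg)_f=\frac{\pi m}2\int\delta(\Omega)\,\mathcal Mf_1f_2\tilde f_3\tilde f_4\ \overline{\Delta h}\,\Delta g .$$
So $\mathcal L$ is bounded, self-adjoint and nonnegative for $(\cdot,\cdot)_f$.

**Smoothing.** Define $\nu_R$ and $\mathcal L_R=2\operatorname{Re}\nu_R+\mathcal L'_R$ by restricting (1) to $|r|\le R$. Let $g^R_\tau=e^{\tau(iq\cdot\nabla\omega-\mathcal L_R)}g$. Write $\|\cdot\|_{\mathcal A}$ for the $\ell^1$ norm of the Fourier coefficients. For $|s|\le\tau_*$ and $0\le\tau\le\tau_*$,
$$\|\nu-\nu_R\|_\infty+\|\mathcal L-\mathcal L_R\|_{C\to C}\le CR^{-2\gamma},\qquad\|g_\tau^R\|_\infty\le Ce^{C\tau},\tag{3}$$
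$$\|e^{-s\nu_R}\|_{\mathcal A}+\|g^R_\tau\|_{\mathcal A}\le R^C.\tag{4}$$

The bounds (3) follow from the previous paragraphs. For (4), use $\|\cdot\|_{\mathcal A}\le C\|\cdot\|_{C^d}$. The function $\nu_R$ is uniformly bounded, and its derivatives of order at most $d$ are $O(R^{d+1})$. This gives the bound for $e^{-s\nu_R}$, and also for $e^{s(iq\cdot\nabla\omega-2\operatorname{Re}\nu_R)}$. The operator $\mathcal L_R'$ has a smooth kernel and maps $C(\mathbb T^d)$ to $C^d$ with norm at most $R^C$. Duhamel's formula and (3) now give the bound for $g^R_\tau$.

## 3. Wick polynomials of the Gibbs state

Let $\xi=(x,\sigma,\pm)$, with $\psi_{(x,\sigma,+)}=a^*_{x\sigma}$ and $\psi_{(x,\sigma,-)}=a_{x\sigma}$. Define $\bar\xi$ by $\psi_{\bar\xi}=\psi_\xi^*$. The *size* of a translation-invariant kernel $K(\xi_1,\dots,\xi_n)$ is $|\Lambda|^{-1}\sum|K|$.

**Clustering theorem** (Salmhofer [15, Theorem 1], with the volume-independent constants of [14]). For small $\lambda$, uniformly in $L$, the truncated correlation function $\langle\psi_{\xi_1};\dots;\psi_{\xi_n}\rangle^{\rm T}$ of order $n\ge4$ has size at most $\lambda C^nn!$. The two-point function differs from its value at $\lambda=0$ by a kernel of size at most $C\lambda$.

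In particular the two-point function has bounded size, and $\|f_\lambda-f\|_\infty\le C\lambda$.

### 3.1 Quasi-orthogonality

Let $\mathcal F=\bigoplus_n\mathcal F_n$ be the Grassmann algebra with generators $\theta_\xi$. Give it the Hilbert norm for which the monomials are orthonormal. For any kernel,
$$\Big\|\sum u(\xi_1,\dots,\xi_n)\theta_{\xi_1}\cdots\theta_{\xi_n}\Big\|\le\sqrt{n!}\,\|u(\cdot)\|_2,\tag{5}$$
with equality if the kernel is antisymmetric. Let $\partial_\xi$ be the left derivative and $\bar\partial_\xi=\partial_{\bar\xi}$. For an operator $Q$ on $\mathcal F_1$, let $d\Gamma(Q)$ be the derivation of $\mathcal F$ extending it.

Let $\operatorname{Op}$ send $\theta_{\xi_1}\cdots\theta_{\xi_n}$ to the antisymmetrized product of $\psi_{\xi_1},\dots,\psi_{\xi_n}$. There is a unique even polynomial $F$ in the $\partial_\xi$, without constant term, such that $\langle\operatorname{Op}u\rangle=(e^Fu)|_{\theta=0}$. Its coefficients are the antisymmetrized truncated correlations. Define
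$$\Phi(u)=\operatorname{Op}(e^{-F}u),\qquad\text{so that}\qquad\langle\Phi(u)\rangle=u|_{\theta=0}.$$

Let $\theta^+_{k\sigma},\theta^-_{k\sigma}\in\mathcal F_1$ correspond to $a^*_{k\sigma},a_{k\sigma}$. Then $\zeta_p(g)=\Phi(\Theta_pg)$, where
$$\Theta_pg=|\Lambda|^{-1/2}\sum_{k,\sigma}g(k)\,\theta^+_{k+p,\sigma}\theta^-_{k\sigma}.$$

Let $\mathsf C$ be the algebra homomorphism of $\mathcal F$ that multiplies $\theta^+_{k\sigma}$ by $\tilde f_\lambda(k)$ and $\theta^-_{k\sigma}$ by $f_\lambda(k)$. It preserves the degree, and $0\le\mathsf C\le1$. The norm $\|A\|_\beta=\langle A^*A\rangle^{1/2}$ is invariant under $\alpha_t$.

**Lemma 2.** If $u,u'$ have degree at most $2N+4$, then
$$\big|\langle\Phi(u)^*\Phi(u')\rangle-(u,\mathsf Cu')\big|\lessapprox\lambda\|u\|\|u'\|.$$
In particular $\|\Phi(u)\|_\beta\le2\|u\|$.

*Proof.* Let $*$ be the antilinear, order-reversing isometry of $\mathcal F$ with $\theta_\xi^*=\theta_{\bar\xi}$. Then $\operatorname{Op}(u)^*=\operatorname{Op}(u^*)$. The map
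$$e^F:\ \theta_X\mapsto\sum_{Y\subset X}\pm\langle\operatorname{Op}\theta_Y\rangle\,\theta_{X\setminus Y}$$
commutes with $*$. Hence $\Phi(u)^*=\Phi(u^*)$.

Take Grassmann sources $\vartheta,\vartheta'$ and put $\mathsf F(\vartheta)=\log\langle e^{\vartheta\cdot\psi}\rangle$. Then $\Phi(e^{\vartheta\cdot\theta})=e^{\vartheta\cdot\psi-\mathsf F(\vartheta)}$, and therefore
$$\langle\Phi(e^{\vartheta\cdot\theta})\Phi(e^{\vartheta'\cdot\theta})\rangle=\exp\Big(\mathsf F(\vartheta+\vartheta')-\mathsf F(\vartheta)-\mathsf F(\vartheta')+\tfrac12[\vartheta\cdot\psi,\vartheta'\cdot\psi]\Big).$$
Every monomial in the exponent contains both sources. So $\langle\Phi(\theta_X)^*\Phi(\theta_{X'})\rangle$ is a signed sum of products of truncated correlations. The sum runs over the partitions of $X\sqcup X'$ in which every block meets both $X$ and $X'$.

The partitions into pairs give $\det(\langle\psi_\xi^*\psi_{\xi'}\rangle)=(\theta_X,\mathsf C\theta_{X'})$. Any other partition defines a tensor product of operators, one per block, mapping its variables in $X'$ to its variables in $X$. By Schur's test, each has norm at most its size. At least one block has order at least four and supplies a factor $\lambda$. There are at most $(CN)^{CN}$ partitions. ∎

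### 3.2 The generator

A *local operator of type $(n_+,n_-)$*, with $n_\pm\ge1$, is an operator
$$B=\sum B(\xi;\xi')\,\theta_{\xi_1}\cdots\theta_{\xi_{n_+}}\partial_{\xi'_1}\cdots\partial_{\xi'_{n_-}}$$
with a translation-invariant kernel.

Let $\iota_n:\ell^2(\Lambda)\to\ell^2(\Lambda^n)$ be the isometry $\delta_x\mapsto\delta_x^{\otimes n}$. On kernels, $B$ acts as a signed sum over the choices of $n_-$ variables. Fix the internal indices $(\sigma,\pm)$ and the relative positions in $B$. The action on the chosen positions is then
$$\iota_{n_+}\iota_{n_-}^*,\quad\text{up to shifts of the individual variables.}\tag{6}$$
The absolute values of the coefficients of these elementary operators sum to the size of $B$. All estimates below are uniform in the shifts and internal indices, and we suppress both.

**Lemma 3.** We have $i[H,\Phi(u)]=\Phi(\mathcal Gu)$, where
$$\mathcal G=\mathcal G_0+\lambda(W_++W_0+W_-)+\lambda^2W_* .$$

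- $\mathcal G_0$ is the derivation with $\mathcal G_0\theta^\pm_{k\sigma}=\pm i\omega_\lambda(k)\theta^\pm_{k\sigma}$.
- $W_+,W_0,W_-$ are local, of bounded size, and of types $(3,1),(2,2),(1,3)$. They are the terms with one, two and three contractions in Wick's theorem for $i[\,{:}H_1{:}\,,\cdot\,]$, in the quasi-free state with occupation $f_\lambda$.
- $W_*$ is a sum of local operators, one for each type with $n_+\le2$ and $n_-\ge3$, of size at most $(Cn_-)^{Cn_-}$.

*Proof.* Up to a constant,
$$H=\sum h_{12}\psi_1\psi_2+\lambda\sum h_{1234}\psi_1\psi_2\psi_3\psi_4,$$
with antisymmetric kernels of bounded size. For $u\in\mathcal F_n$ the anticommutation relations give
$$\psi_\xi\operatorname{Op}u=\operatorname{Op}\big((\theta_\xi+\tfrac12\bar\partial_\xi)u\big),\qquad(\operatorname{Op}u)\psi_\xi=(-1)^n\operatorname{Op}\big((\theta_\xi-\tfrac12\bar\partial_\xi)u\big).$$
So, under $\operatorname{Op}$, the map $i[H,\cdot]$ corresponds to
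$$2i\sum h_{12}\theta_1\bar\partial_2+i\lambda\sum h_{1234}\big(4\theta_1\theta_2\theta_3+\theta_1\bar\partial_2\bar\partial_3\big)\bar\partial_4 .$$

To obtain $\mathcal G$, conjugate by $e^F$. This replaces $\theta_\xi$ by $\theta_\xi+F_\xi$, where $F_\xi=[F,\theta_\xi]$. Move all $\theta$'s to the left. The terms with no $\theta$ sum to zero, because
$$(\mathcal Gu)|_{\theta=0}=\langle i[H,\Phi(u)]\rangle=0\quad\text{for all }u.$$
What remains is
$$2i\sum h_{12}\theta_1\bar\partial_2+i\lambda\sum h_{1234}\,\theta_1\Big(4\theta_2\theta_3+12\theta_2F_3+12F_2F_3+12\{F_2,\theta_3\}+\bar\partial_2\bar\partial_3\Big)\bar\partial_4 .$$

Keeping only the quadratic part of $F$ is ordinary quasi-free Wick ordering. It gives the Hartree–Fock derivation $\mathcal G_0$ and the operators $W_+,W_0,W_-$. Every other term contains a truncated correlation of order at least four and has at least three derivatives. Each correlation is attached to $h_{1234}$ by at least one index, so the clustering theorem gives the stated sizes. ∎

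Put $U_t=e^{t\mathcal G_0}$, a unitary group. By (5) and (6),
$$\|(\mathcal G-\mathcal G_0)u\|\lessapprox\lambda\|u\|\qquad\text{if }\deg u\le2N+2.\tag{7}$$
For any Lipschitz curve $u(s)$ in $\mathcal F$, Duhamel's formula gives
$$\alpha_t\Phi(u(0))-\Phi(u(t))=\int_0^t\alpha_{t-s}\Phi\big(\mathcal Gu(s)-\dot u(s)\big)\,ds.\tag{8}$$

## 4. The pruned expansion and its trees

Let $\Sigma$ be the derivation that multiplies $\theta^-_{k\sigma}$ by $\nu_R(k)$ and $\theta^+_{k\sigma}$ by $\overline{\nu_R(k)}$. Put $S_t=e^{t(\mathcal G_0-\lambda^2\Sigma)}$. Define
$$u_0(t)=S_t\theta^-_{k\sigma}\ \text{ in case (a)},\qquad u_0(t)=\Theta_p\,g^R_{\lambda^2t}\ \text{ in case (b)}.$$
For $1\le j\le N$, let $u_j(0)=0$ and
$$\dot u_j=\big(\mathcal G_0-\lambda^2\Sigma-\lambda^2\kappa_j(\lambda^2t)\big)u_j+\lambda W_+u_{j-1},\qquad\kappa_j(\tau)=e^{j/10}\,\mathbf 1_{j>M(\tau)}.\tag{9}$$
The term $\kappa_j$ is the pruning. The degree of $u_j$ is $2j+1$ in case (a) and $2j+2$ in case (b). We will apply (8) to $u=\sum_{j=0}^Nu_j$.

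### 4.1 Tree amplitudes

Consider a rooted tree with between $1$ and $N$ vertices. The root has three or four outgoing edges. Every other vertex has one incoming and three outgoing edges. An edge that does not end at a vertex is a *leaf*. Attach the following data.

- Each vertex $v$ has a variable time $s_v\in[0,T]$ and carries $\lambda\iota_n$, where $n$ is its number of outgoing edges.
- Each leaf $e$ has a fixed final time $t_e\in[0,T]$.
- An edge $e$ from time $s$ to time $s'$ carries convolution by $K_e=P_{\pm(s'-s)}*\chi_e(s,s')$. The sign is fixed for each edge, and $\|\chi_e\|_1\le R^C$.
- The root has an input $\phi(s_{\rm root})\in\ell^2(\Lambda)$ of norm at most $R^C$.

Thus
$$\|K_e\|_2\le\|K_e\|_{\rm op}\le R^C,\qquad\|K_e\|_4\le R^Cb(s'-s).$$
Composing these maps gives $A(\mathbf s)\in\ell^2(\Lambda^{\rm leaves})$. A *tree amplitude* is an integral $A=\int w(\mathbf s)A(\mathbf s)\,d\mathbf s$, where $w$ is any measurable function with $|w|\le1$.

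**Representation.** Let $j\ge1$ and $s\le t\le T$. Take the antisymmetric kernel of $u_j(s)$ and apply $S_{t-s}$ to any subset of its variables. Each component of the result is a linear combination of tree amplitudes whose weights vanish unless all $s_v\le s$. The coefficients do not depend on $s,t$, and their absolute values sum to $\lessapprox1$.

To see this, iterate Duhamel's formula in (9), and use (6) and (4). The time ordering and the pruning factors go into $w$, and the shifts go into the $\chi_e$.

In case (b), the kernel of $u_0$ is $\iota_2\phi$, with $\phi=|\Lambda|^{-1/2}e^{ipx}$, followed by a convolution in one variable. This convolution has $\ell^1$ norm at most $R^C$ by (4), and it can be placed on either variable. Place it on the variable on which the first $W_+$ does not act. This produces a root with four outgoing edges.

### 4.2 Two leaves rarely meet

Given leaves $e_1,e_2$, let $A^\circ$ be the restriction of $A$ to $x_{e_1}=x_{e_2}$. Call the common position $z$.

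**Lemma 4.** Let $A$ be a tree amplitude.

(i) $\|A\|_2\lessapprox1$.

(ii) Let $a\ge0$. If $w$ vanishes unless all $s_v\le\min(t_{e_1},t_{e_2})-a$, then $\|A^\circ\|_2\lessapprox\lambda(1+a)^{-\gamma}$.

(iii) Suppose $t_{e_1}=t_{e_2}=t$ and $w$ vanishes unless all $s_v\le t$. If $\|\varphi\|_1\le1$, then convolution in $z$ satisfies $\|\varphi*A^\circ\|_2\lessapprox\lambda\|\varphi\|_2^{\gamma/2}$.

*Proof.* For an edge $e$ starting at time $s$, let $\mathsf T_e$ be the operator defined by $e$ and everything below it. Let $\mathsf T_e'$ be a second copy, with starting time $s'$ and its own vertex times. The operator $G_e=(\mathsf T'_e)^*\mathsf T_e$ is a convolution on $\Lambda$. We claim that
$$\iint\|G_e\|_{\rm op}\lessapprox1,\qquad\iint\|G_e\|_4\lessapprox b(s-s'),\tag{10}$$
where the integrals run over both copies of the vertex times below $e$.

For a leaf this is Lemma 1. Otherwise $e$ ends at a vertex $v$, whose outgoing edges have kernels $G_1,G_2,G_3$. The operator $\iota_3^*(G_1\otimes G_2\otimes G_3)\iota_3$ is convolution by the pointwise product $G_1G_2G_3$. By induction,
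$$\iint\|G_1G_2G_3\|_1\le\iint\|G_1\|_4\|G_2\|_4\|G_3\|_2\lessapprox b(s_v-s_v')^2.\tag{11}$$
Moreover
$$G_e=\lambda^2P_{\pm((s_v-s_v')-(s-s'))}*\chi*(G_1G_2G_3),\qquad\|\chi\|_1\le R^C.$$
Integrate over $s_v,s_v'$, using (2) and $\lambda^2T=\tau_*$. This proves (10). Each edge and each vertex costs one factor $R^C$, so the total cost is $R^{CN}$.

**(i)** Apply (11) at the root, bounding a possible fourth factor in $\ell^\infty$. This gives
$$\|A\|_2^2\lessapprox\lambda^2\iint_{[0,T]^2}b(s-s')^2\,ds\,ds'\lessapprox1.$$

**(ii)** Label the two leaves so that the parent $v$ of $e_1$ is at least as far from the root as the parent of $e_2$. Then either both leaves issue from $v$, or $e_2$ is not below $v$.

Fix the times of $v$ and of its descendants. Cut the tree just above $v$, and integrate the remaining times against $w$. This gives a function $Y$ with $\|Y\|_2\lessapprox1$, by (i). If $v$ is the root, $Y=w\phi$. Let $y$ be the position of $v$, and let $X$ collect the positions of the leaves not below $v$, other than $e_2$. Put
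$$Z(y,z,X)=\begin{cases}K_{e_1}(z-y)K_{e_2}(z-y)\,Y(y,X)&\text{if both leaves issue from }v,\\ K_{e_1}(z-y)\,Y(y,z,X)&\text{otherwise.}\end{cases}$$

Let $G$ be the pointwise product of the $G_e$ over the one or two remaining outgoing edges of $v$. Then
$$\|A^\circ\|_2^2=\lambda^2\iint\sum_{z,X}\big(Z'(\cdot,z,X),\,G*Z(\cdot,z,X)\big),\tag{12}$$
integrated over both copies of the times that were fixed.

If $G$ has two factors, its operator norm is at most the product of their $\ell^2$ norms. So in all cases (10) gives $\iint\|G\|_{\rm op}\lessapprox1$ for fixed $s_v,s_v'$. Therefore
$$\|A^\circ\|_2\lessapprox\lambda\int ds_v\,\sup\|Z\|_2,\tag{13}$$
where the supremum is over the times of the descendants of $v$.

In the first case, $\|Z\|_2\lessapprox b(t_{e_1}-s_v)\,b(t_{e_2}-s_v)$. Then (13), Cauchy–Schwarz and (2) give the claim.

In the second case $G$ has two factors, so (10) gives $\iint\|G\|_2\lessapprox b(s_v-s_v')^2$. For fixed $z,X$, the inequalities of Young and Hölder give
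$$|(Z',G*Z)|\le\|G\|_2\|Z'\|_{4/3}\|Z\|_{4/3},\qquad\|Z(\cdot,z,X)\|_{4/3}\le\|K_{e_1}\|_4\|Y(\cdot,z,X)\|_2 .$$
Sum over $z,X$ by Cauchy–Schwarz. Then (12) yields
$$\|A^\circ\|_2^2\lessapprox\lambda^2\iint_{s,s'\le t_{e_1}-a}b(t_{e_1}-s)\,b(s-s')^2\,b(t_{e_1}-s')\,ds\,ds'\le C\lambda^2(1+a)^{-2\gamma}.$$

**(iii)** The proof of (ii) used the support condition only at $v$. So the part of $w$ with $s_v\le t-a$ contributes $\lessapprox\lambda(1+a)^{-\gamma}$.

For the other part, use (13) with $Z$ replaced by its convolution with $\varphi$ in $z$. In both cases Cauchy–Schwarz gives
$$\sum_{y,X}\|Z(y,\cdot,X)\|_1^2\lessapprox1,\qquad\text{hence}\qquad\|\varphi*Z\|_2\lessapprox\|\varphi\|_2.$$
This part therefore contributes $\lessapprox\lambda a\|\varphi\|_2$. Take $a=\|\varphi\|_2^{-1/2}$. ∎

A local operator with $n_-\ge2$ restricts at least two variables to a diagonal. So for $j\ge1$ and $t\le T$,
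$$\|u_j\|\lessapprox1,\qquad\|W_0u_j\|+\|W_*u_j\|\lessapprox\lambda.\tag{14}$$

We also need a one-vertex smoothing bound. Let $K_1,K_2,K_3$ be edge kernels from time $s$ to time $t$. Let $\phi(s)$ take values in $\ell^2(\Lambda)\otimes\mathcal H$, for any Hilbert space $\mathcal H$. Squaring, using (11) for three leaves, and applying Young's inequality in time gives
$$\Big\|\int_0^t(K_1\otimes K_2\otimes K_3)\,\iota_3\phi(s)\,ds\Big\|^2\le R^C\int_0^t\|\phi(s)\|^2ds.\tag{15}$$

## 5. The collision terms

The next lemma shows that an operator of type $(1,3)$ acts, to leading order, only on the three variables created last. Its estimates for overlapping diagonals are in the spirit of [7].

Let $r_0=\lambda^{-1/4}$ and $\varepsilon(t)=\lambda^{\gamma/2}+\mathbf 1_{t\le r_0}$. Note that $\lambda^2\int_0^T\varepsilon\lessapprox\lambda^{\gamma/2}$.

**Lemma 5.** Let $B$ be local, of type $(1,3)$ and bounded size. On $\mathcal F_1\oplus\mathcal F_2$ define
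$$Q_B=\int_0^{r_0}BU_rW_+U_{-r}\,dr.$$
The integrand has norm at most $Cb(r)^2$, so $\|Q_B\|\le C$. For $t\le T$ and $2\le j\le N$,
$$\|Bu_1-\lambda Q_Bu_0\|+\|Bu_j-\lambda\,d\Gamma(Q_B|_{\mathcal F_1})u_{j-1}\|\lessapprox\lambda\varepsilon(t).$$

*Proof.* By (9), for every $j\ge1$,
$$Bu_j(t)=\lambda\int_0^tD(r)\,BS_rW_+u_{j-1}(t-r)\,dr.\tag{16}$$
The pruning factor satisfies $0\le D\le1$ and $1-D(r)\lessapprox\lambda^2r$.

The operator $W_+$ replaces one variable, at position $y$, by three *new* variables. These are propagated by edge kernels $K_1,K_2,K_3$ of duration $r$. Let $\tilde u(y,\dots)$ be the kernel of $u_{j-1}(t-r)$, with $S_r$ applied to all the other, *old*, variables. The operator $B$ sets three variables equal to a position $x$. We sort the terms by the number of new variables among these three.

First let $j\ge2$, so that Lemma 4 applies to $\tilde u$.

*Two new variables.* The third new variable is obtained from $y$ by a bounded convolution. By Lemma 4(ii), applied for each value of $x-y$, the term has norm
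$$\lessapprox\|(K_1K_2)(x-y)\,\tilde u(y,x,\dots)\|_2\lessapprox\lambda\|K_1K_2\|_2\lessapprox\lambda b(r)^2 .$$
Its integral over $r$ is $\lessapprox\lambda$.

*One new variable.* The other two new variables are obtained from $y$ by a bounded operator. The term has norm
$$\lessapprox\|K_1\|_\infty\|\tilde u(y,x,x,\dots)\|_2\lessapprox\lambda b(r).$$
Its integral is $\lessapprox\lambda T^{1/2-\gamma}\lessapprox\lambda^{2\gamma}$.

*No new variable.* Three old variables are restricted to a diagonal. Their final time is $t$, while all vertex times are at most $t-r$. Lemma 4(ii) with $a=r$ gives
$$\|\tilde u(y,x,x,x,\dots)\|_2\lessapprox\lambda(1+r)^{-\gamma}.$$
By (15), the integral over $r$ has norm
$$\lessapprox\lambda\Big(\int_0^T(1+r)^{-2\gamma}dr\Big)^{1/2}\lessapprox\lambda^{2\gamma}.$$

*Three new variables.* These terms sum to $d\Gamma(E_r|_{\mathcal F_1})\,S_ru_{j-1}(t-r)$, where $E_r=BS_rW_+S_{-r}$.

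For $j=1$ we do not discard any term, and we write $BS_rW_+u_0(t-r)=E_rS_ru_0(t-r)$.

On $\mathcal F_1\oplus\mathcal F_2$ only terms with three or two new variables occur. They are controlled by $\|K_1K_2K_3\|_1$ and $\|K_1K_2\|_\infty$ respectively. Hence $\|E_r\|\lessapprox b(r)^2$ on this space. With $U_r$ in place of $S_r$, the $K_i$ are shifts of $P_{\pm r}$, and the bound becomes $Cb(r)^2$.

It remains to evaluate the retained terms. For $t\le r_0$ their integral is $\lessapprox1$, which suffices. For $t>r_0$, the range $r>r_0$ contributes $\lessapprox r_0^{-2\gamma}=\lambda^{\gamma/2}$. For $r\le r_0$ we have
$$\|E_r-BU_rW_+U_{-r}\|\lessapprox\lambda^2r,\qquad\|S_ru_{j-1}(t-r)-u_{j-1}(t)\|\lessapprox\lambda r .$$
The second bound holds because $\|\dot u_{j-1}-(\mathcal G_0-\lambda^2\Sigma)u_{j-1}\|\lessapprox\lambda$, by (9) and (14) or by the definition of $u_0$. These replacements, together with replacing $D$ by $1$, cost $\lessapprox\lambda r_0^2=\lambda^{1/2}$.

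Multiplying all errors by the prefactor $\lambda$ in (16) proves the lemma. ∎

**Lemma 6.** On $\mathcal F_1$ we have $\|Q_{W_-}+\Sigma\|\le CR^{-2\gamma}$. In case (b), with $\tau=\lambda^2t\le\tau_*$,
$$\|Q_{W_-}u_0+\Theta_p\mathcal L_Rg^R_\tau\|\le Ce^{C\tau}R^{-2\gamma},\qquad\|W_0u_0\|\lessapprox\lambda^2 .$$

*Proof.* By Lemma 5, the range $R\le r\le r_0$ contributes $O(R^{-2\gamma})$ to $Q_{W_-}$. We compute the integrand for $r\le R$.

Let an index $i$ stand for $(k_i,\sigma_i)$. Then $H_1=\frac14\sum\mathcal V_{12,34}\,a_1^*a_2^*a_4a_3$, with
$$\mathcal V_{12,34}=|\Lambda|^{-1}\delta_{k_1+k_2,k_3+k_4}\big(\hat V(k_1-k_3)\delta_{\sigma_1\sigma_3}\delta_{\sigma_2\sigma_4}-\hat V(k_1-k_4)\delta_{\sigma_1\sigma_4}\delta_{\sigma_2\sigma_3}\big).$$
The spin sum is
$$\sum_{\sigma_2,\sigma_3,\sigma_4}\mathcal V_{12,34}\mathcal V_{1'2,34}=2|\Lambda|^{-2}\mathcal M\,\delta_{11'}\,\delta_{k_1+k_2,k_3+k_4}.$$

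In the next four displays, $f$, $\Omega$ and $\mathcal K$ are formed with $f_\lambda$ and $\omega_\lambda$. Wick's theorem gives the following formulas and their images under $*$:
$$W_+\theta_1^+=\frac i2\sum_{2,3,4}\mathcal V_{12,34}\,\theta_3^+\theta_4^+\theta_2^-,\qquad W_-\theta_3^+\theta_4^+\theta_2^-=i\sum_1\mathcal V_{12,34}(f_2\tilde f_3\tilde f_4+\tilde f_2f_3f_4)\,\theta_1^+ .$$
Hence
$$W_-U_rW_+U_{-r}\theta_1^+=-|\Lambda|^{-2}\sum_{k_2,k_3}e^{-ir\Omega}\mathcal K\ \theta_1^+ .$$
In degree two, with $p=0$,
$$U_rW_+U_{-r}\sum_1g_1\theta_1^+\theta_1^-=\frac i4\sum\mathcal V_{12,34}\,e^{-ir\Omega}\,\Delta g\ \theta_3^+\theta_4^+\theta_2^-\theta_1^- .$$
The operator $W_-$ contracts three of these four factors. Leaving out either $\theta^-$ gives, after relabelling, $-\frac12|\Lambda|^{-2}\sum e^{-ir\Omega}\mathcal K\,\Delta g\,\theta_1^+\theta_1^-$. Leaving out either $\theta^+$ gives the same expression with $e^{ir\Omega}$. Thus $W_-U_rW_+U_{-r}\Theta_0g=\Theta_0g'$, where
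$$g'(k_1)=-|\Lambda|^{-2}\sum_{k_2,k_3}2\cos(r\Omega)\,\mathcal K\,\Delta g .$$

For $p\ne0$ the same contractions occur. The result is $\Theta_pg'$, where in each contraction some arguments of $\hat V,\omega_\lambda,f_\lambda$ are shifted by $O(|p|)$. The argument of $g$ is either the outgoing momentum or can be taken as a summation variable, so it needs no shift.

Replace $f_\lambda,\omega_\lambda$ by $f,\omega$, and then $p$ by $0$. After integration over $r\le R$, this costs $C\lambda R^2$ in degree one and $C\lambda R^2\|g\|_\infty$ in degree two. As $L\to\infty$ the Riemann sums converge uniformly, also over the compact family $\{g^R_\tau\}_{\tau\le\tau_*}$. Comparison with (1) proves the first two claims.

For the last claim, $W_0$ contracts both factors of $\theta^+_{k+p}\theta^-_k$. The two orders in the commutator combine to
$$\tilde f_\lambda(k+p)f_\lambda(k)-f_\lambda(k+p)\tilde f_\lambda(k)=f_\lambda(k)-f_\lambda(k+p)=:\varphi(k).$$
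Hence $\|W_0\Theta_pg\|\le C\|g\|_\infty X^{1/2}$, where $X=|\Lambda|^{-1}\sum_k\varphi(k)^2$. It suffices to show $X\le C|p|^2$ for $p\neq0$.

Bogoliubov's inequality [13], for an operator $B$ that conserves particle number, states that
$$|\langle[A,B]\rangle|^2\le\tfrac\beta2\,\langle AA^*+A^*A\rangle\,\langle[B^*,[H,B]]\rangle .$$
Take $A=\zeta_p(\varphi)^*$ and $B=\sum_{k,\sigma}a^*_{k+p,\sigma}a_{k\sigma}$. Then $\langle[A,B]\rangle=m|\Lambda|^{1/2}X$, and $\langle AA^*+A^*A\rangle\le CX$ by Lemma 2. The density mode $B$ commutes with $H_1$, so
$$[B^*,[H,B]]=\sum_{k,\sigma}\big(\omega(k+p)+\omega(k-p)-2\omega(k)\big)a^*_{k\sigma}a_{k\sigma}.$$
This operator has norm at most $C|p|^2|\Lambda|$. Therefore $X\le C|p|^2$. ∎

## 6. The pruned trees are negligible

**Lemma 7.** For $\tau=\lambda^2t\le\tau_*$,
$$\sum_{j=1}^Nj\|u_j\|\le Ce^{M(\tau)/4},\qquad\sum_{j=1}^N\kappa_j(\tau)\|u_j\|\le Ce^{-M(0)/10},\qquad\|u_N\|\le\lambda^{10}.$$

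*Proof.* Let $y_j(\tau)=\|u_j(\tau/\lambda^2)\|^2$. The adjoint $W_+^*$ is local, of type $(1,3)$ and bounded size. Lemma 5 and (14) give
$$\lambda^{-1}|(u_j,W_+u_{j-1})|=\lambda^{-1}|(W_+^*u_j,u_{j-1})|\le Cj\,y_{j-1}+R^{CN}\varepsilon .$$
Also $\|\Sigma u_j\|\le Cj\|u_j\|$, and $\mathcal G_0$ is skew-adjoint. So (9) implies
$$y_j'\le Cj(y_j+y_{j-1})-2\kappa_jy_j+R^{CN}\varepsilon .$$
The constant in the first term depends only on the model.

Put $\mathcal Y=\sum_{j=1}^Je^jy_j$. For a constant $C_1$ depending only on the model,
$$\mathcal Y'\le\sum_{j=1}^Je^j(C_1j-2\kappa_j)y_j+Cy_0+R^{CN}\varepsilon .$$
This fixes $C_1$. If $j>M(\tau)$, then $2\kappa_j\ge C_1j$, because $M\ge\ell^{0.35}$. So the sum is at most $C_1M\mathcal Y=\frac12M'\mathcal Y$. Since $y_0\le Ce^{C\tau}$ and $\mathcal Y(0)=0$,
$$\mathcal Y(\tau)\le e^{M(\tau)/2}\int_0^\tau e^{-M(s)/2}\big(Ce^{Cs}+R^{CN}\varepsilon(s/\lambda^2)\big)ds\le e^{M(\tau)/2}.$$
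Thus
$$\|u_j\|\le e^{M(\tau)/4-j/2}\qquad(1\le j\le J).\tag{17}$$

For $j>J$ the pruning is always on, so $\kappa_j=e^{j/10}$. On the old variables, $S_{t-s}$ has norm at most $e^{Cj\lambda^2(t-s)}\le e^{\kappa_j\lambda^2(t-s)/2}$. Apply (15) to Duhamel's formula for $u_j$. The normalization (5) and the choice of the branching variable cost $Cj^2$. We obtain
$$\sup_t\|u_j\|\le Cj^2R^C\kappa_j^{-1/2}\sup_t\|u_{j-1}\|\le e^{-j/40}\sup_t\|u_{j-1}\|,\tag{18}$$
where the last step uses $\log R=o(J)$.

By (17) and (18), $\|u_j\|\le e^{-j/4}$ for all $j>M(\tau)$. Together with (17), this gives the first two claims. Finally,
$$\|u_N\|\le e^{-J^2/40}\le e^{-\ell^{1.1}/40}\le\lambda^{10}.\qquad∎$$

## 7. Proof of the theorem

Let $u=\sum_{j=0}^Nu_j$ and $\mathsf z=\sum_{j=1}^NW_0u_j$. Since $u_0$ has degree at most two, $W_-u_0=W_*u_0=0$. By (9),
$$\mathcal Gu-\dot u=\lambda\mathsf z+\mathcal E_1+\mathcal E_2+\mathcal E_3,$$
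where
$$\begin{aligned}
\mathcal E_1&=\lambda W_+u_N+\lambda^2\Sigma u_N+\lambda W_0u_0+\lambda^2W_*u,\\
\mathcal E_2&=\lambda^2\sum_{j=1}^N\kappa_ju_j,\\
\mathcal E_3&=(\mathcal G_0u_0-\dot u_0+\lambda W_-u_1)+\sum_{j=1}^{N-1}(\lambda W_-u_{j+1}+\lambda^2\Sigma u_j).
\end{aligned}$$

**Step 1: the errors $\mathcal E_i$.** In case (a), $W_0u_0=0$. So in both cases (14) and Lemmas 6 and 7 give
$$\int_0^T\|\mathcal E_1\|\lessapprox\lambda,\qquad\int_0^T\|\mathcal E_2\|\le C\tau_*e^{-\ell^{0.35}/10}.$$

In case (a), $\mathcal G_0u_0-\dot u_0=\lambda^2\Sigma u_0$. In case (b), for large $L$,
$$\omega_\lambda(k+p)-\omega_\lambda(k)=\lambda^2q\cdot\nabla\omega(k)+O(\lambda^3).$$
Hence $\mathcal G_0u_0-\dot u_0=\lambda^2\Theta_p\mathcal L_Rg^R_\tau$ up to an error $\lessapprox\lambda^3$. Apply Lemma 5 with $B=W_-$, and then Lemmas 6 and 7:
$$\int_0^T\|\mathcal E_3\|\le R^{CN}\lambda^{\gamma/2}+C\tau_*R^{-2\gamma}\big(e^{C\tau_*}+e^{M(\tau_*)/4}\big)\le R^{-\gamma}.$$
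Here we used $M(\tau_*)=\ell^{0.37}=o(\log R)$.

By Lemma 2 and the invariance of $\|\cdot\|_\beta$, each $\mathcal E_i$ contributes at most $2\int_0^T\|\mathcal E_i\|$ to the norm of (8).

**Step 2: the term $\lambda\mathsf z$.** The bound $\|\mathsf z\|\lessapprox\lambda$ from (14) is not enough, so we use oscillation in time.

By (6), the kernel of $\mathsf z(s)$ is a combination of terms $\iota_2A^\circ(s)$. Here $A(s)$ is a tree amplitude with all final times equal to $s$. The operator $\iota_2^*(P_{\pm r}\otimes P_{\pm r})\iota_2$, with either choice of each sign, is convolution by the pointwise product $\varphi_r=P_{\pm r}P_{\pm r}$. This product satisfies
$$\|\varphi_r\|_1\le1,\qquad\|\varphi_r\|_2\le Cb(r)^2\le C(1+|r|)^{-1}.$$
On the other variables $U_r$ is unitary. Lemma 4(ii) and (iii) therefore give
$$\big|\big(U_{-s'}\iota_2A^\circ(s'),\,U_{-s}\iota_2A^\circ(s)\big)\big|\lessapprox\lambda^2(1+|s-s'|)^{-\gamma/2}.$$
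Integrate this bound and sum over the terms. For every interval $I\subset[0,T]$ of length at most $\delta:=\lambda^{-1/2}$,
$$\Big\|\int_IU_{-s}\mathsf z(s)\,ds\Big\|\lessapprox\lambda\delta^{1-\gamma/4}.$$

By (7), (8) and Lemma 2, for $0\le r\le\delta$,
$$\|\alpha_r\Phi(\mathsf z(s))-\Phi(U_r\mathsf z(s))\|_\beta\lessapprox\lambda^2\delta .$$
Divide $[0,t]$ into at most $1+T/\delta$ intervals of length at most $\delta$. On an interval with right endpoint $t'$, write $\alpha_{t-s}=\alpha_{t-t'}\alpha_{t'-s}$ and use the last two bounds. We obtain
$$\Big\|\lambda\int_0^t\alpha_{t-s}\Phi(\mathsf z(s))\,ds\Big\|_\beta\lessapprox\frac{\lambda T}\delta\big(\lambda\delta^{1-\gamma/4}+\lambda^2\delta^2\big)\lessapprox\lambda^{\gamma/8}.$$

**Step 3: conclusion.** Inserting Steps 1 and 2 into (8) gives
$$\sup_{t\le T}\|\alpha_t\Phi(u_0(0))-\Phi(u(t))\|_\beta\le e^{-\ell^{0.34}}.\tag{19}$$

Let $u'=\theta^-_{k\sigma}$ in case (a), and $u'=\Theta_ph$ in case (b). Pair (19) with $\Phi(u')$ by Cauchy–Schwarz, and apply Lemma 2. Since $\mathsf C$ preserves the degree, only $u_0$ contributes to the leading term:
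$$\big|\langle\Phi(u')^*\alpha_t\Phi(u_0(0))\rangle-(u',\mathsf Cu_0(t))\big|\le Ce^{-\ell^{0.34}}.$$

The leading term equals
$$f_\lambda(k)\,e^{-it\omega_\lambda(k)-\tau\nu_R(k)}\quad\text{in case (a)},$$
$$\frac m{|\Lambda|}\sum_kf_\lambda(k)\tilde f_\lambda(k+p)\,\overline{h(k)}\,g^R_\tau(k)\quad\text{in case (b)}.$$
Replace $f_\lambda$ by $f$, replace $\tilde f(k+p)$ by $\tilde f(k)$, and remove the cutoff $R$ using (3). The total cost is $Ce^{C\tau_*}(\lambda+R^{-2\gamma})$. As $L\to\infty$, the Riemann sum converges uniformly in $\tau\le\tau_*$. For small $\lambda$ the errors add up to at most $e^{-\ell^{1/3}}$. This proves (a) and (b). ∎

**Proof of the corollary.** By stationarity and Lemma 2, $|\langle\mathcal J\alpha_t(\mathcal J)\rangle|\le\|\mathcal J\|_\beta^2\le C$ for all $t$. The semigroup $e^{-\tau\mathcal L}$ is a contraction. After the substitution $\tau=\lambda^2t$, the range $\tau>\tau_*$ therefore contributes $o(1)$ to both Laplace transforms. On $[0,\tau_*]$, apply part (b) with $p=q=0$ and $g=h=\partial_1\omega$. ∎
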